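\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Ca}{Ca\mathbb{P}^2}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The weak Blaschke conjecture for $\HP^m$]{On the weak Blaschke conjecture for Zoll metrics on quaternionic projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Zoll metric on $\HP^m$ has the volume of the canonical metric with the same length of geodesics. First we determine the cohomology ring of the manifold of geodesics, for all manifolds of quaternionic or Cayley type, up to one odd integer. Then, in the quaternionic case, we use the higher Franz--Reidemeister torsion of a bundle of path spaces to identify this integer with the first Pontryagin class. These two results also give a sharp lower bound for the volume, and show that infinitely many manifolds homotopy equivalent to $\HP^2$ carry no Zoll metric.
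\end{abstract}

\maketitle
\tableofcontents

Following Besse \cite{Be}, we call a Riemannian manifold a \emph{C-manifold} if all its geodesics are closed with the same least period. We call it \emph{Zoll} if, in addition, they have no self-intersections. The compact rank one symmetric spaces (CROSSes) are Zoll. By the Bott--Samelson theorem, a simply connected C-manifold has the integral cohomology ring of a CROSS, its \emph{model}. Berger conjectured that, on simply connected manifolds, equality of the periods follows from closedness. For spheres this is due to Gromoll and Grove \cite{GG} in dimension two, Radeschi and Wilking \cite{RW} in dimensions at least four, and Dittmer \cite{Di} in dimension three.

Equality of the periods constrains the volume. Weinstein \cite{We} proved that a C-manifold $M^n$ with geodesics of length $\ell$ satisfies
\[
\vol(M)=i(M)\,(\ell/2\pi)^n\,\vol(\sph^n)
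\]
for an integer $i(M)$, the \emph{Weinstein integer}. The \emph{weak Blaschke conjecture} says that on a CROSS this integer does not depend on the metric. On projective spaces it is a necessary condition for the expected uniqueness of the canonical metric \cite[Question 8.9.1]{BM}.

The conjecture was proved for spheres by Weinstein and Yang \cite{We,Y1}, and for complex projective spaces by Reznikov \cite{Re}; see also \cite{Y2}. For Blaschke metrics, whose injectivity radius equals their diameter, the volume is known for every model through work of Reznikov, surveyed in \cite{Mc}. A proof that Blaschke metrics are symmetric has recently been announced \cite{OA}. Zoll metrics on $\HP^m$, $m\geq2$, are not known to be Blaschke, and we are aware of no earlier determination of their volume. It is given by our main result.

\begin{theorem}\label{T:main}
Let $M$ be a smooth manifold homeomorphic to $\HP^m$, $m\geq 2$. Every Zoll metric on $M$ with geodesics of length $\pi$ has the canonical volume $\pi^{2m}/(2m+1)!$.
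\end{theorem}

Theorem \ref{T:main} follows from two general results. To state them, put
\[
I_m(d)=\frac12\sum_{a=0}^{m-1}\binom{m-1+a}{2a}\frac{(2a)!\,(2m-2a)!}{a!\,(m-a)!\,m!}\,(2d)^{2a}.
\]
For example, $I_2(d)=4d^2+3$. We write $x$ for a generator of the ring $H^*(M;\ZZ)$.

\begin{theorem}\label{T:volume}
Let $M$ be a simply connected C-manifold with model $\HP^m$, $m\geq2$, or with model $\Ca$ and $m=2$. Then $i(M)=I_m(d)$ for an odd integer $d$, which is divisible by $3$ in the Cayley case. In particular, $i(M)$ is at least the Weinstein integer of the model.
\end{theorem}

The integer $d$ is a characteristic number of the negative bundle along the prime geodesics, so a priori it depends on the metric. The second result removes this dependence.

\begin{theorem}\label{T:p1}
Let $M$ be a simply connected Zoll manifold with model $\HP^m$, $m\geq 2$. Then $p_1(M)=2(m-1)\,d\,x$, with $d$ as in Theorem \ref{T:volume}. Hence the Weinstein integer of $M$ depends only on its homeomorphism type.
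\end{theorem}

Eells and Kuiper \cite{EK} constructed infinitely many smooth manifolds with the cohomology of $\HP^2$. By B\'erard-Bergery \cite{BB} and Tang and Zhang \cite{TZ}, each has a metric in which all geodesics through one point are simple closed curves of equal length. In general this cannot be achieved at all points.

\begin{corollary}\label{C:planes}
A simply connected Zoll manifold $M$ with model $\HP^2$ satisfies
\[
i(M)=p_1^2[M]+3,\qquad p_1^2[M]\equiv4\pmod 5.
\]
It is homeomorphic to $\HP^2$ if and only if $i(M)=7$. Infinitely many pairwise non-homeomorphic smooth manifolds are homotopy equivalent to $\HP^2$ and admit no Zoll metric.
\end{corollary}

The proofs have three ingredients.
\begin{enumerate}
\item \emph{Sweep-outs}: the negative directions along the prime geodesics sweep out a bundle of spheres in $M$, each of which represents a generator.
\item \emph{Unimodularity}: this bundle yields two relations in the cohomology of a compactification of $TM$. They generate all relations over $\ZZ$, and this leaves only the parameter $d$.
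\item \emph{Higher torsion}: the paths shorter than a closed geodesic form a smooth bundle over the complement of the diagonal in $M\times M$. Its torsion sees the negative bundle near the diagonal, and sees $TM$ once an end point is set free.
\end{enumerate}
The use of equivariant Morse theory for the volume problem goes back to Reznikov, and our treatment of the free loop space follows \cite{RW}. Concordance theory was applied to path spaces by Weiss \cite{Ws} in his work on pinching. The torsion invariant that we use is due to Igusa and Klein; see \cite{Ig}.

Some questions remain open. For the Cayley plane we obtain only the inequality in Theorem \ref{T:volume}. The proof of Theorem \ref{T:p1}, and hence that of Theorem \ref{T:main}, needs the geodesics to be simple. We also do not know whether $d\neq\pm1$ occurs for some manifold of quaternionic type.

Section \ref{S:loops} constructs the sweep-outs, Section \ref{S:ring} computes the cohomology of the manifold of geodesics, and Section \ref{S:torsion} deals with higher torsion. The results above are deduced in Section \ref{S:proofs}. The appendix contains a technical transfer formula.

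\section{Free loop space, and sweep-outs}\label{S:loops}

From now on $M$ is a simply connected C-manifold with geodesics of length $1$ and
\[
H^*(M)=\ZZ[x]/(x^{m+1}),\qquad \deg x=k,\qquad n=\dim M=km,
\]
where $k=4$ and $m\geq2$, or $k=8$ and $m=2$. Coefficients are integral unless stated otherwise. We use the following notation:
\begin{itemize}
\item $\pr\colon T^1M\to M$ is the unit tangent bundle. The geodesic flow is a free action of $\sph^1=\RR/\ZZ$ on $T^1M$.
\item $G=T^1M/\sph^1$ is the \emph{manifold of geodesics}. It is closed and simply connected, of dimension $2n-2$.
\item $L\to G$ is the oriented plane bundle with $S(L)=T^1M$, and $u$ is its Euler class.
\item $\Lambda M$ is the space of $H^1$-loops, and $M\subset\Lambda M$ is the set of constant loops.
\end{itemize}
Weinstein's theorem \cite{We} states that
\begin{equation}\label{E:weinstein}
2\,i(M)=|\langle u^{n-1},[G]\rangle|.
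\end{equation}

All normal Jacobi fields along a closed geodesic are periodic. The energy on $\Lambda M$ is therefore a Morse--Bott function. Its critical manifolds are $M$ and the sets $K_j\cong T^1M$ of $j$-fold geodesics. The negative bundle of $K_1$ is $\sph^1$-equivariant, so it is pulled back from a bundle $\N\to G$, which we orient.

\begin{lem}\label{L:index}
A prime geodesic has index $k-1$, both as a closed geodesic and as a geodesic with fixed end points. A fibre of the negative disc bundle of $K_1$ generates $\pi_{k-1}(\Lambda M,M)\cong\pi_k(M)$.
\end{lem}
\begin{proof}
A periodic vector field along a closed geodesic $c$ is the sum of a periodic Jacobi field and a field vanishing at $c(0)$. The first summand lies in the kernel of the index form, so the two indices agree. If $\lambda$ is the index of $K_1$, the Morse index theorem shows that $K_j$ has index $j\lambda+(j-1)(n-1)$. Thus the first non-zero group $H_i(\Lambda M,M)$ occurs for $i=\lambda$, and it is generated by a fibre of the negative disc bundle of $K_1$. Since $\pi_i(\Lambda M,M)\cong\pi_{i+1}(M)$, the Hurewicz theorem gives both claims.
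\end{proof}

Put $W=\N\oplus L$ and $P=S(W)$. Then $P\to G$ is a bundle of $k$-spheres, and it contains $S(L)=T^1M$.

\begin{prop}\label{P:sweep}
There is a continuous map $f\colon P\to M$ which equals $\pr$ on $T^1M$, and whose restriction to each fibre generates $\pi_k(M)$.
\end{prop}
\begin{proof}
The loops of energy less than $1$ admit an $\sph^1$-equivariant deformation retraction onto $M$. Embed a small negative disc bundle of $K_1$ equivariantly in $\Lambda M$, and apply this retraction along an outer collar. We obtain an equivariant map
\[
\Phi\colon D(\N)\times_GT^1M\to\Lambda M
\]
which sends $(0,v)$ to the geodesic with initial vector $v$, and sends the boundary to constant loops. Define
\[
f\big(\xi,\sqrt{1-|\xi|^2}\,v\big)=\Phi(\xi,v)(0).
\]
For $|\xi|=1$ the right hand side is independent of $v$, by equivariance. So $f$ is well defined and continuous. On a fibre, $f$ is the adjoint of the map $\Phi(\cdot,v)\colon(D^{k-1},\sph^{k-2})\to(\Lambda M,M)$, and Lemma \ref{L:index} applies.
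\end{proof}

\section{Cohomology of the manifold of geodesics}\label{S:ring}

In this section we compute the ring $H^*(G)$ and the number \eqref{E:weinstein}. Define polynomials $h_j$ in two variables $y,q$ by
\[
h_0=1,\qquad h_1=y,\qquad h_{j+1}=yh_j-qh_{j-1}.
\]
If $y=\alpha+\beta$ and $q=\alpha\beta$, then $h_j=\sum_i\alpha^i\beta^{j-i}$, and
\begin{equation}\label{E:powers}
\alpha^j=h_{j-1}\alpha-qh_{j-2},\qquad \alpha^{j+1}+\beta^{j+1}=2h_{j+1}-yh_j .
\end{equation}
We abbreviate $s=u^{k/2}$.

\begin{prop}\label{P:ring}
There are a class $t\in H^k(G)$ which pulls back to $\pr^*x$, and an odd integer $d$, such that
\[
H^*(G)=\ZZ[u,t]/(h_m,h_{m+1}),\qquad y=2t+s,\qquad 4q=y^2-2dys+s^2.
\]
Moreover $p_{k/2-1}(\N)=u^{k/2-2}(2dy-s)$. If $k=8$, then $3$ divides $d$.
\end{prop}

\subsection{A compactification}
Let $X$ be obtained from the disc bundle $D(TM)$ by collapsing each orbit of the geodesic flow in its boundary. It is a closed manifold, the union of $D(TM)$ and $D(L)$, and it contains $M$ and $G$. Denote by $\mu\in H^n(X)$ the class dual to $M$. Denote by $u\in H^2(X)$ the class dual to $G$, with the sign chosen so that it extends $u\in H^2(G)$.

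\begin{lem}\label{L:additive}
The groups $H^*(G)$ and $H^*(X)$ are free and vanish in odd degrees. Furthermore:
\begin{enumerate}
\item The restriction $H^*(X)\to H^*(M)$ is onto, with kernel $uH^*(X)$.
\item The restriction $H^*(X)\to H^*(G)$ is onto. Its kernel is $\mu H^*(X)$, and this is also the annihilator of $u$.
\item If $t\in H^k(X)$ restricts to $x$, then $u$ and $t$ generate $H^*(X)$, with no relation in degrees $\leq n$.
\item In even degrees $\leq n$, a class on $X$ is the same as a pair of classes on $G$ and on $M$ with equal pull-backs to $T^1M$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\chi(M)=m+1\neq0$, the Gysin sequence of $\pr$ shows that $H^j(T^1M)$ is free for $j<n$, and zero for odd $j<n$. By induction, the Gysin sequence of $T^1M\to G$ gives the same for $H^j(G)$. Poincar\'e duality then shows that $H^n(G)\cong H_{n-2}(G)$ is free, and next that all of $H^*(G)$ is free and even.

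By the Thom isomorphism, the sequences of the pairs $(X,M)$ and $(X,G)$ now become
\begin{gather*}
0\to H^{j-2}(G)\to H^j(X)\to H^j(M)\to0,\\
0\to H^{j-n}(M)\to H^j(X)\to H^j(G)\to 0.
\end{gather*}
Multiplication by $u$ is restriction to $G$ followed by the injection in the first line. Multiplication by $\mu$ is restriction to $M$ followed by the injection in the second. This proves (1) and (2), and (3) follows by induction on the degree. Part (4) is the Mayer--Vietoris sequence.
\end{proof}

\subsection{Two relations}
Let $\alpha=f^*x\in H^k(P)$. By Proposition \ref{P:sweep} and the Leray--Hirsch theorem, $1,\alpha$ is a basis of $H^*(P)$ over $H^*(G)$. Hence
\[
\alpha^2=y\alpha-q
\]
for unique classes $y\in H^k(G)$ and $q\in H^{2k}(G)$. Put $\beta=y-\alpha$, so that $q=\alpha\beta$.

Let $\varepsilon$ be the Euler class of the vertical tangent bundle of $P$. Up to sign, it has the form $2\alpha-y'$ with $y'\in H^k(G)$. Since $\varepsilon^2=p_{k/2}(W)$ lies in $H^*(G)$, we get $y'=y$. With $w=p_{k/2-1}(\N)$ this yields
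\begin{equation}\label{E:disc}
\pm\varepsilon=\alpha-\beta,\qquad y^2-4q=p_{k/2}(W)=u^2w .
\end{equation}
Along $T^1M\subset P$ the vertical tangent bundle has a trivial summand, so there $\alpha=\beta=\pr^*x$. By Lemma \ref{L:additive}, the classes $y$ and $q$ extend uniquely to classes on $X$ restricting to $2x$ and $x^2$ on $M$. The class $w$ extends too, and $y^2-4q=u^2w$ holds on $X$ because it holds on $G$ and on $M$.

\begin{lem}\label{L:relations}
In $H^*(X)$ we have $h_m=\pm\mu$ and $2h_{m+1}=yh_m$.
\end{lem}
\begin{proof}
As $\alpha^{m+1}=0$, formula \eqref{E:powers} shows that $h_m$ vanishes on $G$. So $h_m$ is a multiple of $\mu$. On $M$ it equals $(m+1)x^m$, while $\mu$ restricts to $\pm\chi(M)x^m$. This gives the first claim.

For the second, glue $P$ and $D(TM)$ along $T^1M$, and call the result $\hat X$. The projection $P\to G$ extends to $\varpi\colon\hat X\to X$. The map $\varpi^*$ is injective, because $H^*(X,G)\cong H^*(\hat X,P)$, the map $H^*(G)\to H^*(P)$ is injective, and $H^{odd}(P)=0$.

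The map $f$ extends to $\hat f\colon\hat X\to M$ by the bundle projection of $D(TM)$. Let $\sigma$ be the involution of $P$ which acts by $-1$ on $\N$ and trivially on $L$. It extends to $\hat X$ by the identity. Since $\N$ has odd rank, $\sigma^*\varepsilon=-\varepsilon$, and so $\sigma^*\alpha=\beta$. Put $\hat\alpha=\hat f^*x$ and $\hat\beta=\sigma^*\hat\alpha$. The identities
\[
\hat\alpha+\hat\beta=\varpi^*y,\qquad\hat\alpha\hat\beta=\varpi^*q
\]
hold on $P$ and on $D(TM)$. They hold on $\hat X$ because $H^{k-1}(T^1M)$ and $H^{2k-1}(T^1M)$ vanish. Therefore
$\varpi^*(2h_{m+1}-yh_m)=\hat\alpha^{m+1}+\hat\beta^{m+1}=0$.
\end{proof}

We also need Steenrod powers. Fix an odd prime $p$, write the total power of $x$ as $\mathcal Px=\sum_j\lambda_jx^j$, and write formally $p(W)=\prod_i(1+z_i)$. The coboundary $H^*(P)\to H^{*+1}(D(W),P)$ sends $\alpha$ to a Thom class $U$. By \eqref{E:powers} it sends $\alpha^j$ to $h_{j-1}U$. It commutes with $\mathcal P$, so Wu's formula for $\mathcal PU$ \cite[\S19]{MS} gives
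\begin{equation}\label{E:wu}
\prod_i\big(1+z_i^{(p-1)/2}\big)=\sum_j\lambda_jh_{j-1}\qquad\text{in }H^*(G;\ZZ/p).
\end{equation}

\subsection{Unimodularity}

\begin{proof}[Proof of Proposition \ref{P:ring}]
Choose $t\in H^k(X)$ restricting to $x$ so that $y=2t+cs$ with $c\in\{0,1\}$. By Lemma \ref{L:additive}(3), $q$ is a uniquely determined integral quadratic form in $s$ and $t$, and $q\equiv t^2$ modulo $u$. Since $u\mu=0$ and there is no torsion, Lemma \ref{L:relations} gives $uh_m=0$ and $h_{m+1}=th_m$. We thus have a surjection
\[
S=\ZZ[u,t]/(uh_m,\;h_{m+1}-th_m)\longrightarrow H^*(X).
\]

\smallskip\noindent\textbf{Step 1.} \emph{This map is an isomorphism.}
Modulo $u$ we have $h_j\equiv(j+1)t^j$. So $S/uS=\ZZ[t]/(t^{m+1})$, which maps isomorphically to $H^*(X)/uH^*(X)$. An element of the kernel $K$ therefore has the form $u\kappa$, and the image of $\kappa$ annihilates $u$. By Lemmas \ref{L:additive}(2) and \ref{L:relations}, we can move $\kappa$ into $K$ by subtracting a multiple of $h_m$. This does not change $u\kappa$. Hence $K=uK$, and $K=0$ because $K$ is graded. Dividing by $\mu=\pm h_m$ gives the stated presentation of $H^*(G)$.

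\smallskip\noindent\textbf{Step 2.} \emph{We have $c=1$ and $w=u^{k/2-2}(2dy+bs)$, where $d\in\ZZ$, $b=\pm1$ and $2d+b\equiv1\pmod4$.}
The ring $S$ has finite rank. So the two homogeneous relations have no common zero other than the origin, over any algebraically closed field. Both lie in the ideal $(y,q)$. Hence the forms $y$ and $q$ have no common non-trivial zero $(s,t)$ in any characteristic.

If $c=0$, then $y$ vanishes identically in characteristic two, while $q$ has a non-trivial zero. So $c=1$. The form $y$ then vanishes at $(s,t)=(-2,1)$, and therefore $q(-2,1)=\pm1$.

For degree reasons $w=u^{k/2-2}(b_1t+b_2s)$ with $b_1,b_2\in\ZZ$. Thus
\[
4q=(2t+s)^2-s(b_1t+b_2s).
\]
Integrality of $q$ forces $b_1=4d$ with $d\in\ZZ$, and $b_2\equiv1\pmod4$. With $b=b_2-2d$ we get $b_1t+b_2s=2dy+bs$ and $q(-2,1)=-b$.

\smallskip\noindent\textbf{Step 3.} \emph{We have $b=-1$ and $d$ odd, and $3$ divides $d$ if $k=8$.}
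Apply \eqref{E:wu} with $p=3$. In degrees below $2k$ it reads $(1+u^2)\,p(\N)=1+\lambda_2y$. Hence
\[
w\equiv u^{k/2-2}(\pm\lambda_2y-s)\pmod 3 .
\]
The classes $u^{k/2-2}y$ and $u^{k/2-2}s$ are independent modulo $3$. So $b=-1$, and $d$ is odd by Step 2. If $k=8$, then $\mathcal P^1x\in H^{12}(M;\ZZ/3)=0$. The Adem relation $\mathcal P^1\mathcal P^1=2\mathcal P^2$ gives $\lambda_2=0$, and so $3$ divides $d$.

The formula for $q$ now follows from \eqref{E:disc}.
\end{proof}

\subsection{The Weinstein integer}

\begin{prop}\label{P:number}
With $d$ as in Proposition \ref{P:ring}, $i(M)=I_m(d)$.
\end{prop}
\begin{proof}
Up to a rescaling of degrees, $R=\ZZ[y,q]/(h_m,h_{m+1})$ is the cohomology ring of the Grassmannian of planes in $\mathbb C^{m+1}$. Its top degree is generated by $q^{m-1}$. A symmetric form $\varphi(\alpha,\beta)$ of degree $2m-2$ equals $q^{m-1}$ times the coefficient of $\alpha^m\beta^m$ in $-\frac12(\alpha-\beta)^2\varphi$. Put $\Delta=y^2-4q=(\alpha-\beta)^2$. For $a+b=m$, the coefficient of $\alpha^m\beta^m$ in $(\alpha+\beta)^{2a}(\alpha-\beta)^{2b}$ is
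\[
\frac1{2\pi}\int_0^{2\pi}(2\cos\theta)^{2a}(2i\sin\theta)^{2b}\,d\theta=(-1)^b\frac{(2a)!\,(2b)!}{a!\,b!\,m!}.
\]
Therefore, for $b\geq 1$,
\begin{equation}\label{E:schubert}
y^{2a}(-\Delta)^{b-1}=\frac12\,\frac{(2a)!\,(2b)!}{a!\,b!\,m!}\;q^{m-1}\qquad\text{in }R.
\end{equation}

We have $s=y-2t$ and $q=t^2+\frac{1-d}2\,y(y-2t)$. So $H^*(G)$ is a free $R$-module with basis $u^i,u^it$, $0\leq i<k/2$. Its top degree is generated by $g=u^{k/2-1}tq^{m-1}$. Since $yq^{m-1}=0$, we have $u^{k/2-1}sq^{m-1}=-2g$.

The class $s$ satisfies $s^2-2dy\,s+\Delta=0$. Apply \eqref{E:powers} to this equation. The constant term has degree above the top degree of $R$, so it vanishes, and
\[
s^{2m-1}=s\sum_{a=0}^{m-1}\binom{m-1+a}{2a}(2dy)^{2a}(-\Delta)^{m-1-a}=I_m(d)\,s\,q^{m-1}
\]
by \eqref{E:schubert}. Hence $u^{n-1}=u^{k/2-1}s^{2m-1}=-2I_m(d)\,g$, and \eqref{E:weinstein} finishes the proof.
\end{proof}

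\section{Higher torsion of path spaces}\label{S:torsion}

In this section $M$ is Zoll and $k=4$. By Proposition \ref{P:ring}, the pull-back of $p_1(\N)$ to $T^1M$ is $4d\,\pr^*x$. We want to compare it with $p_1(M)$.

\subsection{Idea behind the proof}
In $\HP^m$, two distinct points $p,p'$ determine the $3$-sphere of isometries between the corresponding quaternionic lines. Near the diagonal these spheres form the sphere bundle of $\N\oplus\RR$. Their union over all $p'$, for fixed $p$, is a thickening of $T^1_pM$. This ties $p_1(\N)$ to $p_1(M)$.

For a general Zoll metric we replace the $3$-sphere by the space of paths from $p$ to $p'$ of length slightly less than $1$. It is no longer a linear sphere bundle, but its higher torsion can play the role of the Pontryagin class.

\subsection{Higher torsion}
We consider smooth bundles $Z\to B$ over compact simply connected manifolds. The fibres are compact and orientable, and may have boundary. Corners are always rounded. Such bundles are unipotent in the sense of \cite{Ig}, so they have a higher Franz--Reidemeister torsion class in $H^4(B;\RR)$. Let $\tr^Z_B\colon H^*(Z;\RR)\to H^*(B;\RR)$ be the transfer, that is, multiplication by the vertical Euler class followed by integration over the fibre.

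A suitable non-zero multiple $\tau(Z)$ of the torsion class has the following properties \cite[Section 3, Propositions 4.4 and 4.5, Section 6.1]{Ig}.
\begin{itemize}
\item[(T1)] It is natural under pull-back and under fibrewise diffeomorphisms.
\item[(T2)] Suppose $Z=Z_1\cup Z_2$, where $Z_1\cap Z_2$ is a codimension zero subbundle of both vertical boundaries. Then
\[
\tau(Z)=\tau(Z_1)+\tau(Z_2)-\tau(Z_1\cap Z_2).
\]
The transfer is additive in the same way.
\item[(T3)] Let $\xi\to Z$ be an oriented vector bundle of rank $j$, and regard $D(\xi)$ and $S(\xi)$ as bundles over $B$. Then
\[
\tau(D(\xi))=\tau(Z),\qquad \tau(S(\xi))=\chi(\sph^{j-1})\,\tau(Z)+(-1)^{j-1}\,\tr^Z_B\,p_1(\xi).
\]
\end{itemize}
Consequently, attaching a family of handles $D(\xi)\times_CD(\eta)$, parametrized by a bundle $C\to B$, with $\xi,\eta$ oriented and $\xi$ of rank $j$, changes $\tau$ by
\begin{equation}\label{E:handle}
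(-1)^j\big(\tau(C)+\tr^C_B\,p_1(\xi)\big).
\end{equation}
A fibrewise Morse function with distinct critical values decomposes a bundle into such families, with $\xi$ the negative bundle \cite[Section 6.2]{Ig}.

\subsection{The bundle of short paths}
Write $\rho(p,p')=\dist(p,p')$.

\begin{lem}\label{L:two}
There is $r_0>0$, less than the injectivity radius, with the following property. If $0<\rho(p,p')\leq r_0$, exactly two geodesics of length less than $1$ join $p$ to $p'$. They have lengths $\rho$ and $1-\rho$, and they are non-degenerate of indices $0$ and $3$. The negative spaces of the longer one form a bundle $\N'$ over $\{0<\rho\leq r_0\}$, and $p_1(\N')$ is the restriction of $4d\,(x\times1)$.
\end{lem}
\begin{proof}
Let $r_1<1/4$ be less than the injectivity radius. Geodesics are simple, so $\dist(\pr(v),\exp(\theta v))$ has a positive minimum on $T^1M\times[r_1,1-r_1]$. Take $r_0$ smaller than this minimum and than $r_1$. A geodesic as in the statement is then either the minimal one or the complementary arc of the same closed geodesic.

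Jacobi fields are periodic, so no conjugate point occurs at times in $[1-r_1,1)$. By Lemma \ref{L:index}, the longer arc is non-degenerate of index $3$. Extension by zero turns its negative space into a maximal negative subspace for the closed geodesic. So $\N'$ is the pull-back of $\N$ under the map sending $(p,p')$ to the initial direction of the longer arc.
\end{proof}

Choose an integer $J$ such that $J^{-1/2}$ is less than the injectivity radius. The broken geodesics $(p_0,\dots,p_J)$ of energy
\[
E=J\sum_i\dist(p_{i-1},p_i)^2<1
\]
form an open subset of $M^{J+1}$, on which $E$ is smooth. With the end points fixed, the critical points of $E$ are the geodesics, with their usual index and nullity \cite[\S16]{Mi}.

Fix a small $r\in(0,r_0/2)$, and put
\[
O=\{\rho\geq r\}\subset M\times M,\qquad Z=\{E\leq(1-r/2)^2,\ (p_0,p_J)\in O\}.
\]
A geodesic of length $1-r/2$ has end points at distance $r/2$. So $(1-r/2)^2$ is a regular value of $E$ on every fibre over $O$. By Ehresmann's theorem, $Z\to O$ is a smooth bundle with compact orientable fibres. The diagonal has codimension at least $8$. Hence $O$ is simply connected and $H^4(O;\RR)=H^4(M\times M;\RR)$.

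\begin{lem}\label{L:tauZ}
We have $\tau(Z)=-2d\,(x\times1+1\times x)$.
\end{lem}
\begin{proof}
Reversal of paths is an automorphism of $Z$ covering the exchange of the two factors. So $\tau(Z)=c\,(x\times1+1\times x)$ for some $c\in\RR$. Over the shell $\{r\leq\rho\leq r_0\}\simeq T^1M$, the energy is a fibrewise Morse function with the two critical points of Lemma \ref{L:two}. By \eqref{E:handle}, there $\tau(Z)=-p_1(\N')$. The classes $x\times1$ and $1\times x$ have the same non-zero restriction to the shell, so $2c=-4d$.
\end{proof}

\subsection{Freeing an end point}
By the Hurewicz theorem and Whitney's embedding theorem, there is an embedded $4$-sphere $\Sigma\subset M$ with $\langle x,[\Sigma]\rangle=1$. Put
\[
Y=O\cap(\Sigma\times M).
\]
This is a bundle over $\Sigma$, whose fibre over $p$ is $M$ minus the open $r$-ball about $p$. We write $Z(Y)$ for $Z|_Y$, \emph{regarded as a bundle over $\Sigma$}, and we compute its torsion in two ways.

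\begin{lem}\label{L:morse}
We have $\tau(Z(Y))=-p_1(M)|_\Sigma$.
\end{lem}
\begin{proof}
The fibre of $Z(Y)$ over $p$ consists of the broken geodesics starting at $p$ with $E\leq(1-r/2)^2$ and $\rho\geq r$. All differentials below are taken along this fibre. As the end point is free and the paths are not constant, $dE$ vanishes nowhere.

Suppose that $dE$ is a positive multiple of $d\rho$ at a point of the face $\{\rho=r\}$. By the first variation formula, the path is a geodesic which crosses the sphere of radius $r$ about $p$ radially outwards at its end point. So it passes through $p$ at distance $r$ before its end. Since geodesics are simple and its length is less than $1$, its length is $r$. Thus $E=r^2$.

Take $a>r^2$ close to $r^2$. A partition of unity now gives a vertical vector field $V$, defined where $E>r^2$, with $dE(V)=-1$ everywhere and $d\rho(V)>0$ along $\{\rho=r\}$. It points inwards along every boundary face of $Z(Y)$. Each of its trajectories starting in $\{E\geq a\}$ reaches $\{E=a\}$ in finite time. Its flow therefore shows that, after rounding corners, $Z(Y)$ is fibrewise diffeomorphic to $Z(Y)\cap\{E\leq a\}$.

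With both end points fixed, the minimal geodesic is a non-degenerate minimum of energy $\rho^2$. By the Morse lemma with parameters, the last set has the form
\[
\{(p,p',\eta):\ \rho\geq r,\ \rho^2+|\eta|^2\leq a\},
\]
where $\eta$ ranges over a vector bundle. This is a linear half-disc bundle over $\{\rho=r\}\cong T^1M|_\Sigma$. Since $n$ is even, (T3) gives $\tau(Z(Y))=\tau(T^1M|_\Sigma)=-p_1(M)|_\Sigma$.
\end{proof}

\begin{lem}\label{L:transfer}
If $r$ is small enough, then $\tau(Z(Y))=-2d(m-1)\,x|_\Sigma$.
\end{lem}
\begin{proof}
By Proposition \ref{P:transfer} in the appendix, $\tau(Z(Y))=\tr^Y_\Sigma\big(\tau(Z)|_Y\big)$. It remains to transfer the class $x\times1+1\times x$. The trivial bundle $\Sigma\times M$ is the union of $Y$ and the disc bundle $\{\rho\leq r\}$. Over $\Sigma\times M$ the transfer of our class is $\chi(M)\,x=(m+1)x$. Over the disc bundle it is the restriction to the diagonal, which is $2x$. Over the common boundary it is zero, since the fibre is closed and of odd dimension. By additivity the transfer over $Y$ is $(m-1)x$, and Lemma \ref{L:tauZ} completes the proof.
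\end{proof}

\section{The proofs of the main theorems}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:p1}]
Lemmas \ref{L:morse} and \ref{L:transfer} give $\langle p_1(M),[\Sigma]\rangle=2(m-1)d$. Since $H^4(M)=\ZZ x$, the formula for $p_1(M)$ follows. By Novikov's theorem \cite{No}, $|d|$ is then an invariant of the homeomorphism type. So is $i(M)=I_m(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For a suitable generator we have $p_1(\HP^m)=2(m-1)x$. By Theorem \ref{T:p1}, every Zoll metric on $M$ has $d=\pm1$, and so has the canonical metric on $\HP^m$. By Proposition \ref{P:number}, all these metrics have Weinstein integer $I_m(1)$. They therefore have the same volume when their geodesics have length $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:volume}]
Propositions \ref{P:ring} and \ref{P:number} give everything except the inequality. The function $I_m$ increases with $|d|$. We have just seen that $I_m(1)=i(\HP^m)$. Finally, $I_2(3)=39=i(\Ca)$; see \cite[Chapter 2]{Be}.
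\end{proof}

\begin{proof}[Proof of Corollary \ref{C:planes}]
We have $p_1^2[M]=4d^2$ and $i(M)=4d^2+3$. The number $p_1^2[M]$ determines the homeomorphism type of $M$ \cite{EK,KS}, and it equals $4$ for $\HP^2$.

For the congruence, apply \eqref{E:wu} with $p=5$. Here $\mathcal Px=x$ for degree reasons, so $p_1(W)^2-2p_2(W)\equiv0$. By Proposition \ref{P:ring}, $p_1(W)=2dy$. The relation $h_2=y^2-q=0$ gives $p_2(W)=y^2-4q=-3y^2$. Thus $(4d^2+6)y^2\equiv0$ modulo $5$. The class $y^2$ is non-zero modulo $5$, because $H^*(G)$ is free over $R=\ZZ[y]/(y^3)$. Hence $4d^2\equiv4\pmod5$.

The Eells--Kuiper manifold $M_j$ has $p_1^2[M_j]=4(2j+1)^2$. It is smoothable if $56$ divides $j$, and it is homotopy equivalent to $\HP^2$ if $12$ divides $j$ \cite{EK,KS}. Take $j=168l$ with $l>0$ and $l\equiv1\pmod5$. Then $2j+1\equiv2$, so $p_1^2[M_j]\equiv1\pmod5$. None of these manifolds admits a Zoll metric.
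\end{proof}

\appendix
\section{A transfer formula}

Formulas for the torsion of a composition of bundles are studied in general in \cite{BDKW,BD}. We deduce the case needed here directly from (T1)--(T3), keeping the notation of Section \ref{S:torsion}.

\begin{prop}\label{P:transfer}
If $r$ is small enough, then $\tau(Z(Y))=\tr^Y_\Sigma\big(\tau(Z)|_Y\big)$.
\end{prop}
\begin{proof}
For a subbundle $Y'\subset Y$ over $\Sigma$, with compact orientable fibres of any dimension, put
\[
\delta(Y')=\tau(Z(Y'))-\tr^{Y'}_\Sigma\big(\tau(Z)|_{Y'}\big).
\]
By (T2), $\delta$ is additive. It vanishes in the following three cases.

\smallskip\noindent(i) \emph{$Y'$ is a linear disc bundle.} Let $\zeta\colon\Sigma\to Y'$ be the zero section. Then $Z|_{Y'}$ is pulled back from $\zeta^*Z$, so $Z(Y')$ is a linear disc bundle over $\zeta^*Z$. By (T1) and (T3), both terms of $\delta(Y')$ equal $\zeta^*\tau(Z)$.

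\smallskip\noindent(ii) \emph{$Y'=\Sigma\times Q$ for a fixed compact submanifold $Q\subset M$.} Decompose $Q$ into handles. Each handle is covered by (i), and each attaching region has smaller dimension than $Q$. So the claim follows from additivity, by induction on $\dim Q$.

\smallskip\noindent(iii) \emph{$Y'$ lies in the shell $\{r\leq\rho\leq r_0\}$.} By Lemma \ref{L:two}, $Z(Y')$ consists of a family of $0$-handles and a family of $3$-handles, both parametrized by $Y'$. All the vector bundles involved are orientable, because the shell is simply connected. By \eqref{E:handle},
\[
\tau(Z(Y'))=\tau(Y')-\big(\tau(Y')+\tr^{Y'}_\Sigma p_1(\N')\big)=-\tr^{Y'}_\Sigma p_1(\N').
\]
On the shell $\tau(Z)=-p_1(\N')$, so $\delta(Y')=0$.

\smallskip
We now cut $Y$ into such pieces. Give $\Sigma$ a round metric. Let $T$ be a thin closed tubular neighbourhood of $\Sigma$ in $M$, and let $Q$ be the closure of $M\setminus T$. For $p\in\Sigma$, let $T_p^+$ be the part of $T$ lying over the round disc of a fixed small radius about $p$. Let $T_p^-$ be the part lying over the complementary disc, which is centred at $-p$. These sets form bundles $T^\pm\subset\Sigma\times M$ over $\Sigma$. Both are linear disc bundles, by parallel transport in the normal bundle of $\Sigma$ along the radii of the two discs.

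We make these choices so that $T^+\subset\{\rho\leq r_0\}$. Then we take $r$ so small that $\{\rho\leq r\}\cap(\Sigma\times M)$ lies in the interior of $T^+$.

Put $F^\pm=T^\pm\cap(\Sigma\times\partial T)$. The bundles $F^+$ and $F^+\cap F^-$ are covered by (iii), and $F^+\cup F^-=\Sigma\times\partial T$ is covered by (ii). By additivity, $\delta(F^-)=0$. The bundle
\[
Y_0=(\Sigma\times Q)\cup T^-
\]
is glued along $F^-$ from pieces covered by (ii) and (i). So $\delta(Y_0)=0$. Finally, $Y$ is the union of $Y_0$ and $T^+\cap Y$ along the vertical boundary of $T^+$. The last two bundles are covered by (iii), and hence $\delta(Y)=0$.
\end{proof}

\end{document}
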